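\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rema}{Remark}
\newtheorem*{qu}{Question}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\av}{av}

\title[Quasi-isometries of nilpotent groups]{The quasi-isometry classification
of nilpotent groups without directions of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is conjectured that quasi-isometric simply connected nilpotent Lie groups
are isomorphic. We prove this when the complexified graded Lie algebra of one
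of the two groups has no nonzero homogeneous element of rank at most one in the
first half of its layers. This covers every metabelian group, and so every
group of class three, whose asymptotic cone is a rigid Carnot group. It also
covers the unitriangular groups and all groups with sufficiently deep
relations. We turn a quasi-isometry into a stationary vector-valued cocycle and
show that, for an extremal invariant measure, the ergodic theorem for this
cocycle holds with a subpolynomial error. The conjecture in full generality is
not settled here.
\end{abstract}

\maketitle

\section{Introduction}

The classification of nilpotent groups up to quasi-isometry has been open since
the work of Gromov \cite{Gr} and Pansu \cite{Pa1,Pa2}. A finitely generated
nilpotent group is virtually a lattice in a simply connected nilpotent Lie
group, so the problem concerns these Lie groups. The conjecture is that two of
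them are quasi-isometric only if they are isomorphic; see \cite{FM,Co}. All Lie
groups in this paper are simply connected and nilpotent, and carry
left-invariant Riemannian metrics.

Let $\h$ be the Lie algebra of $H$, with lower central series
$\h=\gamma_1\h\supset\gamma_2\h\supset\cdots$. The spaces
$V_j=\gamma_j\h/\gamma_{j+1}\h$ are the layers of a graded Lie algebra
$\operatorname{gr}\h$, which is the Lie algebra of the asymptotic cone of $H$.
The \emph{rank} of $v\in V_j\otimes\C$ is the rank of $\ad v$ on
$\operatorname{gr}\h\otimes\C$. Our main result is the following.

\begin{thm}[Classification theorem]\label{main1}
Let $k\ge1$ be such that $\gamma_{k+1}\h$ is abelian. Suppose that every
nonzero element of $V_j\otimes\C$, $1\le j\le k$, has rank at least two. Then
every simply connected nilpotent Lie group quasi-isometric to $H$ is isomorphic
to $H$.
\end{thm}

For a group of class $s\ge2$ one can take $k=\lfloor s/2\rfloor$, and for a
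metabelian group one can take $k=1$. The condition on $V_1$ says exactly that
the cone is a \emph{rigid} Carnot group, that is, one whose contact vector
fields form a finite-dimensional space \cite{DR,OW}. The conjecture therefore
holds for all metabelian groups with rigid cone. Examples of arbitrary class
are given in Section~\ref{appl}.

Pansu proved that $\operatorname{gr}\h$ is a quasi-isometry invariant, which
settles the conjecture in class two. In higher class, uncountably many groups
can have the same cone. Shalom \cite{Sh} separated some of them by their Betti
numbers, and Sauer \cite{Sa} by the real cohomology algebra; see \cite{GK} for
groups without lattices. Llosa Isenrich, Pallier and Tessera \cite{LPT}
separated others by Dehn functions. As far as we know, these invariants have
not been shown to determine the group for any of the classes of cones above.

Our starting point is Bj\"orklund's approach to the asymptotic shape theorem
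\cite{Bj}, which builds on \cite{BD}. There, a stationary random semimetric is
written as the norm of an additive vector-valued cocycle, and the cocycle is
estimated by averaging over paths. In a reflexive space it is asymptotically
linear, by a maximal inequality and a splitting into an invariant part and
coboundaries. We apply this scheme to a quasi-isometry $\phi\colon G\to H$. Its
translates generate a compact $G$-space, over which the distance of $H/[H,H]$
pulls back to a random semimetric on $G$. Ergodic theorems of this kind on
nilpotent groups can be found in \cite{Au,CF,AY}. Their error term is only
sublinear, which is too coarse to see the difference between $\h$ and
$\operatorname{gr}\h$. The main step of our proof supplies a rate.

\begin{thm}[Rate of convergence]\label{main2}
Suppose that the cone of $H$ is rigid and that $G$ is quasi-isometric to $H$.
There are then a quasi-isometry $\psi\colon G\to H$ and a surjective
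homomorphism $\ell\colon G\to V_1$ such that the abelianization
$p\colon G\to V_1$ of $\psi$ satisfies, for every $\sigma>0$,
\[
|p(xg)-p(x)-\ell(g)|\le C_\sigma\,(1+d(e,g))^\sigma\qquad\forall x,g\in G.
\]
\end{thm}

The rate comes from choosing an ergodic measure for which the mean of the
cocycle has maximal norm. Maximizing a derivative in order to force regularity
is an idea familiar from Preiss \cite{Pr}. We also borrow the rank-one
criterion for finite type from \cite{DR,OW}, and an absorption argument from
Simon \cite{Si}. Rigidity of maps between the cones themselves is studied
in~\cite{KMX}.

Theorem~\ref{main1} falls short of the full conjecture. For instance, it says
nothing about groups whose cone is a model filiform group.

\section{Cocycles of quasi-isometries}

\subsection{Filtrations and dilations}

We will prove a slightly more general statement than Theorem~\ref{main1}. A
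\emph{filtration} of $\h$ is a chain of ideals
$\h=\h^1\supset\h^2\supset\cdots$, ending in $0$, with
$[\h^i,\h^j]\subset\h^{i+j}$. We write $H^j$ for the corresponding subgroups
and $V_j=\h^j/\h^{j+1}$. Let $\mathfrak s$ be the subalgebra of the graded Lie
algebra $\bigoplus_j V_j\otimes\C$ generated by $V_1\otimes\C$.

\begin{defn}[Stiff group]
The group $H$ is \emph{stiff} if there are a filtration and an integer $k\ge1$
such that $\h^{k+1}$ is abelian and
\begin{equation}\label{rank}
\dim_\C[\mathfrak s,v]\ge2\qquad\text{for all nonzero }v\in V_j\otimes\C,\
1\le j\le k.
\end{equation}
\end{defn}

\begin{defn}[Coarse submersion]
A map $\phi\colon G\to H$ is a \emph{coarse submersion} if, for some $C$,
\begin{enumerate}
\item[(i)] $d(\phi(x),\phi(y))\le Cd(x,y)+C$ for all $x,y\in G$;
\item[(ii)] for all $x\in G$ and $h\in H$ there is $y\in G$ with
$d(\phi(y),h)\le C$ and $d(x,y)\le Cd(\phi(x),h)+C$.
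\end{enumerate}
\end{defn}

Quasi-isometries, surjective homomorphisms and their compositions are coarse
submersions.

\begin{thm}[Quotient theorem]\label{quot}
If $H$ is stiff and there is a coarse submersion $G\to H$, then there is a
surjective homomorphism $G\to H$.
\end{thm}

Throughout this section we fix a coarse submersion and a filtration satisfying
\eqref{rank}, and constants may depend on them. The commutativity of $\h^{k+1}$
is used only at the end of Section~\ref{lift}.

We identify groups with their Lie algebras by the exponential map. Let
$X_1,\dots,X_n$ be a basis of a complement $U_1$ of $[\g,\g]$. Extend it to a
basis of $\g$ made of iterated brackets of the $X_i$, such that those of length
at least $i$ span $\gamma_i\g$, and declare this basis orthonormal. The
brackets of length $i$ span a space $U_i$. The projection
$\pi\colon G\to U_1$ is a homomorphism. A vector-valued function $b+M\pi$, with
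$b$ constant and $M$ linear, is called \emph{affine} with \emph{slope} $M$. We
view elements of $\g$ as left-invariant vector fields, which are divergence
free, and write $\nabla w=(X_1w,\dots,X_nw)$. Linear maps on $U_1$ carry the
Hilbert--Schmidt norm.

Let $\delta_r$ act on $U_i$ as multiplication by $r^i$. For $r\ge1$ let $G_r$
be the group with bracket $\delta_r^{-1}[\delta_r\cdot,\delta_r\cdot]$, so that
$\delta_r\colon G_r\to G$ is an isomorphism. Its structure constants are
polynomials in $1/r$. The limit $G_\infty$ has a graded Lie algebra $\g_\infty$
generated by $U_1$. Lebesgue measure is bi-invariant on each $G_r$. We realize
$V_j$ as the orthogonal complement of $\h^{j+1}$ in $\h^j$ and define
$\delta_r$ and $H_r$ in the same way.

We write $B(x,r)$ for closed balls in $G$, $B_r=B(e,r)$, and $\av_B$ for the
average over $B$. By Guivarc'h's estimates \cite{Gu}, there are open cubes
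$Q,Q'$ centered at $0$ with
\begin{equation}\label{box}
\delta_rQ\subset B_r\subset\delta_rQ'\qquad\forall r\ge1.
\end{equation}
In particular, $B_r$ has volume comparable to $r^q$, where
$q=\sum_i\dim\gamma_i\g$.

\begin{lem}\label{paths}
There are indices $i_1,\dots,i_J$ and polynomials $t_1,\dots,t_J$ in $y$ and
$1/r$ such that $y=\exp(t_1X_{i_1})\cdots\exp(t_JX_{i_J})$ in $G_r$, for all
$y$ and all $r\ge1$.
\end{lem}

\begin{proof}
For a basis vector $Y=[X_a,[X_b,\dots]]\in U_i$, let $g_Y(t)$ be the
corresponding group commutator of $\exp tX_a,\exp X_b,\dots$ in $G_r$. It is
polynomial in $t$ and $1/r$, and equals $tY$ modulo deeper layers. The
$Y$-coordinate of $\prod_Yg_Y(t_Y)$ is therefore $t_Y$ plus a polynomial in
$1/r$ and the variables of earlier layers. Such a triangular system has a
polynomial inverse.
\end{proof}

Applied to $y^{-1}y'$, the lemma gives a path $\mathsf p(y,y')$ from $y$ to
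$y'$ in $G_r$ made of flow lines of the $X_i$. If $y,y'$ lie in a bounded cube
$\Omega$, these paths have bounded length and stay in a larger cube $\Omega^+$,
uniformly in $r$. Moreover, for $F\ge0$,
\begin{equation}\label{pathav}
\int_\Omega\int_\Omega\Big(\int_{\mathsf p(y,y')}F\Big)^2dy\,dy'
\le C\int_{\Omega^+}F^2 .
\end{equation}
To see this, use the Cauchy--Schwarz inequality, substitute $y'=yg$, and note
that right translations preserve Lebesgue measure.

For a smooth map $\phi$ into $H$ put $A_\phi=\phi^{-1}d\phi$, regarded as a
function with values in $\operatorname{Hom}(\g,\h)$. We will use the
Maurer--Cartan equation and the gauge formula:
\begin{gather}
A_\phi[X,Y]-[A_\phi X,A_\phi Y]=X(A_\phi Y)-Y(A_\phi X),\label{MC}\\
A_{\phi\exp u}=e^{-\ad u}A_\phi+\frac{1-e^{-\ad u}}{\ad u}\,du .\label{gauge}
\end{gather}
The right side of \eqref{gauge} is polynomial in $u$.

\subsection{The ergodic theorem and extremal measures}\label{erg}

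We first smooth the given coarse submersion $\phi$, which we may take to be
Borel. For a compactly supported probability measure $\lambda$ on $H$, the
equation $\int\log(b^{-1}h)\,d\lambda(h)=0$ can be solved one layer at a time
(compare \cite{BK}). Its unique solution $b$ is a polynomial in finitely many
moments of $\lambda$ and is equivariant under left translations. Fix a smooth
probability density $\chi$ with compact support in $Q$. Replace $\phi(x)$ by
the solution $b$ for the image under $\phi$ of $\chi(x^{-1}g)\,dg$. This moves
$\phi$ a bounded distance, and now $A_\phi$ and all of its left-invariant
derivatives are bounded.

The group $G$ acts on the right on maps fixing the identity by
\[
(\psi\cdot g)(y)=\psi(g)^{-1}\psi(gy).
\]
Let $\mathcal X$ be the closure of $\{\phi\cdot g:g\in G\}$ in the local
$C^\infty$ topology. It is a compact $G$-space consisting of coarse
submersions. Let $a_\psi\colon G\to\h/[\h,\h]$ be the abelianization of $\psi$.
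This is an additive cocycle:
\[
a_\psi(gg')=a_\psi(g)+a_{\psi\cdot g}(g').
\]
Thus $|a_\psi(g)-a_\psi(g')|$ is a random semimetric on $G$, as in \cite{Bj}.
For an invariant probability measure $\mu$ on $\mathcal X$, define a linear map
$L_\mu$ on $U_1$ by $L_\mu X_i=\int X_ia_\psi(e)\,d\mu(\psi)$.

\begin{pro}[Ergodic theorem]\label{ergthm}
If $\mu$ is ergodic, then $L_\mu$ is onto $\h/[\h,\h]$ and
$\sup_{B_r}|a_\psi-L_\mu\pi|=o(r)$ for $\mu$-almost every $\psi$.
\end{pro}

\begin{proof}
Let $F$ be a bounded Borel function on $\mathcal X$ with mean zero, and let
$\zeta\in C_c(\g)$. We claim that
$\int F(\psi\cdot\delta_ry)\zeta(y)\,dy\to0$ almost surely. If
$F(\psi)=F_0(\psi\cdot g)-F_0(\psi)$ with $F_0$ bounded, this follows from a
change of variables, because $\delta_r^{-1}g\to0$. By ergodicity, such
coboundaries span a dense subspace of the mean zero functions in $L^2(\mu)$.
Since the balls $B_r$ are doubling, the maximal operator
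$\sup_{r\ge1}\av_{g\in B_r}|F(\psi\cdot g)|$ is of weak type $(1,1)$ \cite{Ca}.
The claim follows.

Put $a_r(y)=r^{-1}(a_\psi-L_\mu\pi)(\delta_ry)$. Since $a_\psi$ is Lipschitz,
\eqref{box} shows that every sequence $r\to\infty$ has a subsequence along
which $a_r$ converges locally uniformly. By the claim, almost surely the
derivatives $X_ia_r$, taken in $G_r$, tend weakly to zero. Every limit is then
annihilated by the $X_i$ on $G_\infty$ and vanishes at $0$, so it is zero.

By condition (ii), every vector of norm $r$ lies within bounded distance of
$a_\psi(B_{Cr+C})$. Hence $L_\mu$ is onto.
\end{proof}

Let $M_\mu\colon U_1\to V_1$ be $L_\mu$ modulo $\h^2$. Since $G$ is amenable,
the invariant probability measures form a nonempty compact convex set. The
continuous convex function $\mu\mapsto|M_\mu|$ attains its maximum at an
extreme point, which is ergodic. We fix such a measure $\mu_0$ and a map $\psi$
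satisfying the conclusion of Proposition~\ref{ergthm}, and put
\[
L=L_{\mu_0},\qquad M_0=M_{\mu_0},\qquad p=\psi\bmod H^2,\qquad v=p-M_0\pi .
\]
Thus $M_0$ is onto, $v\colon G\to V_1$ is Lipschitz, $v(e)=0$, and
$\sup_{B_r}|v|=o(r)$. The maximality of $|M_0|$ enters only through the next
lemma.

\begin{lem}\label{flat}
For every $\eps>0$ there is a smooth function $p'\colon G\to V_1$ such that
$p'-p$ is bounded, $|dp'|\le C$ with $C$ independent of $\eps$, and
$|\nabla p'|^2\le|M_0|^2+\eps$.
\end{lem}

\begin{proof}
Let $0<\kappa<1\le T$, and let $s_0$ be the class of $G$. By doubling, there is
a smooth partition of unity $(\zeta_z)$, indexed by a maximal $T$-separated set
in $G$, with $\zeta_z$ supported in $B(z,CT)$ and $\sum_z|d\zeta_z|\le C/T$.
For $g\in B_{CT}$ put
\[
p_z(zg)=\int p(z\,\delta_{\kappa T}(y)\,g)\,\chi(y)\,dy,\qquad
p'=\sum_z\zeta_zp_z .
\]
Let $\lambda$ be the law of $h=g^{-1}\delta_{\kappa T}(y)g$ under
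$\chi(y)\,dy$. Left translations commute with left-invariant derivatives, so
$|dp_z|\le\sup|dp|$ and
\[
p_z(zg)=\int p(zgh)\,d\lambda(h),\qquad
\nabla p_z(zg)=\int\nabla p(zgh)\,d\lambda(h).
\]
In $G_T$, the element $\delta_T^{-1}h$ is the conjugate of $\delta_\kappa y$ by
an element of a fixed bounded set. Its coordinates are therefore $O(\kappa)$,
and \eqref{box} gives $|p_z-p|\le C(\kappa^{1/s_0}T+1)$.

For fixed $\kappa$, the densities of $\delta_T^{-1}h$ are uniformly Lipschitz
with uniformly bounded supports. So the measures $\lambda$ are asymptotically
right-invariant as $T\to\infty$, uniformly in $g$. Every limit of their images
under the maps $h\mapsto\psi\cdot zgh$ is thus an invariant measure on
$\mathcal X$. By maximality, $\limsup_{T\to\infty}\sup_{z,g}|\nabla
p_z(zg)|\le|M_0|$. Since
\[
dp'=\sum_z\zeta_z\,dp_z+\sum_z(p_z-p)\,d\zeta_z ,
\]
it suffices to take $\kappa$ small and then $T$ large.
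\end{proof}

The function $v'=p'-M_0\pi$ satisfies
$|\nabla v'|^2\le\eps-2\langle M_0,\nabla v'\rangle$. Integrating against a
cutoff function, we get, for $r\ge1$ and every constant $b$,
\begin{equation}\label{energy}
\av_{B(x,r/2)}|\nabla v'|^2\le C\eps+\frac Cr\av_{B(x,r)}|v'-b| .
\end{equation}

\subsection{The linearized equation}

Let $1\le j\le k$ and let $M\colon U_1\to V_1$ be linear. For a function
$W=\sum_{l\ge j}W_l$ on an open subset of $G_\infty$, with $W_l$ taking values
in $V_l$, define
\[
D_iW=\sum_{l\ge j}\big(X_iW_{l+1}+[MX_i,W_l]\big),\qquad 1\le i\le n,
\]
where the bracket is that of $H_\infty$. Put $DW=(D_1W,\dots,D_nW)$. The next
lemma extends the criterion of \cite{DR,OW}, which concerns $j=1$. We write
$\partial^\alpha$ for ordinary partial derivatives on $\g$.

\begin{lem}[Finite type]\label{finite}
For every $d_0$ there are $N\ge2$ and a compact neighborhood $\mathcal U$ of
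$M_0$ with the following property. If $j\le k$, $M\in\mathcal U$ and
$|\alpha|=N$, then
\[
\partial^\alpha W_j=P_\alpha DW\qquad\text{for all smooth }W,
\]
where $P_\alpha$ is a differential operator which annihilates polynomials of
degree at most $d_0$. The coefficients of $P_\alpha$ are polynomials. Their
degrees and sizes, and the order of $P_\alpha$, are bounded uniformly in
$M\in\mathcal U$.
\end{lem}

\begin{proof}
Let $\mathcal E$ be the complex enveloping algebra of $\g_\infty$, graded by
$\deg U_i=i$. An element $E\otimes\lambda$ of $\mathcal E\otimes(\h^j)^*$
stands for the operator $W\mapsto E(\lambda W)$. We give $V_l^*$ the degree
$-l$. For $\lambda\in V_l^*$ with $l>j$, the operator $\lambda D_i$ is then
homogeneous of degree $1-l$. Let $\mathcal N$ be the quotient of
$\mathcal E\otimes(\h^j)^*$ by the left submodule these operators generate. We
first show that $\mathcal N$ is finite-dimensional when $M=M_0$.

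The quotient $\mathcal N/[\g_\infty,\g_\infty]\mathcal N$ is a finitely
generated module over $\C[X_1,\dots,X_n]$. Its fiber at $\xi\in\C^n$ is dual to
the space of complex vectors $(W_l)_{l\ge j}$ with
\[
[M_0X_i,W_l]=-\xi_iW_{l+1}\qquad\text{for all }i\text{ and all }l\ge j.
\]
Suppose that $\xi\ne0$. On the span of the $W_l$, the operators $\ad M_0X_i$
are multiples of a single operator, so they commute. The $M_0X_i$ span $V_1$,
and hence $[\mathfrak s,W_j]\subset\C W_{j+1}$. Now \eqref{rank} gives $W_j=0$,
and then all the $W_l$ vanish. So the module is supported at the origin and is
finite-dimensional.

To pass to $\mathcal N$, we use a general fact. Let $\mathfrak a$ be a
finite-dimensional, positively graded Lie algebra and $\mathcal N$ a finitely
generated graded $\mathfrak a$-module. If
$\mathcal N/[\mathfrak a,\mathfrak a]\mathcal N$ is finite-dimensional, then so
is $\mathcal N$. We prove this by induction on
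$\dim[\mathfrak a,\mathfrak a]$. Take a nonzero homogeneous central element
$Z\in[\mathfrak a,\mathfrak a]$. By induction, $\mathcal N/Z\mathcal N$ is
finite-dimensional. The grading is bounded below, so $\mathcal N$ is finitely
generated over $\C[Z]$. On the finite-dimensional module
$\mathcal N/(Z-1)\mathcal N$, the element $Z$ acts as the identity and has
trace zero. This module is therefore zero. Hence $\mathcal N$ is a torsion
$\C[Z]$-module, and it is finite-dimensional.

It follows that $\mathcal N$ vanishes in some degree $d\ge0$. This says that a
linear map between finite-dimensional spaces, depending continuously on $M$, is
onto. So it remains true in a compact neighborhood $\mathcal U$ of $M_0$. Since
$\mathcal E$ is generated in degree one, $\mathcal N$ then vanishes in all
degrees from $d$ on.

Consequently, if $E\in\mathcal E$ is homogeneous of degree at least $d+j$, then
$EW_j$ is a combination of terms $E'\lambda D_iW$, with $\lambda\in V_l^*$ and
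$\deg E'=\deg E+l-j-1\ge\deg E$. The coefficients can be chosen continuous in
$M$. By homogeneity, $\partial^\alpha$ is a combination, with polynomial
coefficients, of operators $E$ of degree at least $|\alpha|$. An operator $E'$
of large degree annihilates all polynomials of degree at most $d_0$. So any
large $N$ will do.
\end{proof}

Let $d_0$ bound the degree in $y$ of $A_\Phi X_i$ for all maps
$\Phi\colon G_r\to H_r$ of the form
\begin{equation}\label{Phi}
\Phi(y)=h_0\exp\big(t_1(y_0^{-1}y)c_{i_1}\big)\cdots
\exp\big(t_J(y_0^{-1}y)c_{i_J}\big),
\end{equation}
where $h_0,y_0$ and $c_1,\dots,c_n\in\h$ are constants and the $t_\nu$ come
from Lemma~\ref{paths}. Take $N$ and $\mathcal U$ from Lemma~\ref{finite}. Fix
$\varphi\in C_c^\infty(Q)$ with $\int\varphi P=P(0)$ for all polynomials $P$ of
degree less than $N$, and define
\[
S_rw(x)=\int w(x\,\delta_ry)\,\varphi(y)\,dy .
\]
The operator $S_r$ fixes affine functions, and
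$|S_rw(x)|\le C\sup_{B(x,r)}|w|$ for $r\ge1$.

For $z\in Q$ we have
$S_rw(x\,\delta_rz)=\int w(x\,\delta_ry)\varphi(z^{-1}y)\,dy$, with the product
taken in $G_r$. The $C^2$ norm of this function of $z$ is at most
$C\av_{B(x,2r)}|w|$. Taylor's formula and \eqref{box} give, for
$1\le t\le r/C$,
\begin{align}
\sup_{B(x,t)}|S_rw-S_rw(x)|&\le C\,(t/r)\av_{B(x,2r)}|w|,\label{S1}\\
\inf_{\ell\text{ affine}}\ \sup_{B(x,t)}|S_rw-\ell|
&\le C\,(t/r)^2\av_{B(x,2r)}|w|.\label{S2}
\end{align}

\begin{pro}[Linearization]\label{lin}
There is $K\ge2$, and for each $C_0$ there is $C$, such that the following
holds. Let $j\le k$, $M\in\mathcal U$ and $1\le\Lambda\le r$. Let
$\phi\colon B(x,Kr)\to H$ and $w\colon B(x,Kr)\to V_j$ be smooth, with
$|\nabla w|\le C_0r^{j-1}$ and
\[
A_\phi X_i=c_i+X_iw+e_i ,\qquad 1\le i\le n.
\]
Here $c_i\in MX_i+\h^2$ is constant, $e_i$ takes values in $\h^{j+1}$, and
$|c_i-MX_i|\le\Lambda$, $|e_i|\le\Lambda$. Then, for every constant $b$,
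\[
|S_rw(x)-S_{r/2}w(x)|\le
C\Lambda+C\Big(\frac\Lambda r+r^{1-j}\|\nabla w\|\Big)\|w-b\|,
\]
where $\|F\|^2=\av_{B(x,Kr)}|F|^2$.
\end{pro}

\begin{proof}
Choose $K$ so that $\delta_rQ^{++}\subset B_{Kr}$ for all $r\ge1$. We rescale,
and until the last step all operations are those of $G_r$ and $H_r$. Put
\[
u(y)=r^{-j}\big(w(x\,\delta_ry)-b_0\big),\qquad
\hat\phi(y)=\delta_r^{-1}\big(\phi(x\,\delta_ry)\big)\exp(-u(y)),
\]
where $b_0$ is chosen so that $u$ has mean zero on $Q^+$. Let $I$ and $I'$ be
the norms of $u$ in $L^2(Q^+)$ and of $\nabla u$ in $L^2(Q^{++})$. We have
$|\nabla u|\le C_0$, hence $|u|\le C$ on $Q^+$, and \eqref{pathav} gives
$I\le CI'$.

Put $\beta=\Lambda r^{-j}\le1$ and $\hat c_i=r\delta_r^{-1}c_i$, so that
$|\hat c_i-MX_i|\le\Lambda/r$. By \eqref{gauge},
$A_{\hat\phi}X_i=\hat c_i+z_i$ on $Q^+$, where $z_i$ takes values in $\h^{j+1}$
and
\begin{equation}\label{z}
z_i=-[\hat c_i,u]+O\big(|u|^2+|u||\nabla u|+\beta\big).
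\end{equation}
So $z=(z_i)$ is bounded, and its norm in $L^2(Q^+)$ is at most $C\tau$, where
$\tau=I+\beta$.

We now compare $\hat\phi$ with a polynomial map. For $y_0\in Q$ let $\Phi$ be
given by \eqref{Phi}, with $h_0=\hat\phi(y_0)$ and $\hat c_i$ in place of
$c_i$, and write $\hat\phi=\Phi\exp f$. Both $\hat\phi(y)$ and $\Phi(y)$ are
obtained from $h_0$ by solving a left-invariant differential equation along
$\mathsf p(y_0,y)$. The driving terms are $\hat c_i+z_i$ and $\hat c_i$,
respectively, and they are bounded. Hence $f$ takes values in $\h^{j+1}$ and
\[
|f(y)|\le C\int_{\mathsf p(y_0,y)}|z|\le C\qquad\forall y\in Q .
\]
By \eqref{pathav}, we can choose $y_0$ so that $f$ has norm at most $C\tau$ in
$L^2(Q)$.

The functions $\nu_i=A_\Phi X_i-\hat c_i$ are polynomials of degree at most
$d_0$ with bounded coefficients. They take values in $\h^{j+1}$, because
$\Phi=\hat\phi$ modulo $H^{j+1}$. Formula \eqref{gauge} gives
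\begin{equation}\label{f}
X_if+[\hat c_i,f]=z_i-\nu_i+O\big(|f|(|f|+|z_i|+|\nu_i|)\big)\quad\text{on }Q.
\end{equation}
In particular $\nu_i=-X_if+O(|f|+|z|)$. We integrate this against finitely many
test functions dual to the monomials of degree at most $d_0$, and obtain
$\sup_Q|\nu_i|\le C\tau$.

Let $W=u+f$, so that $W_j=u$. By \eqref{z} and \eqref{f}, the function
$X_if+[\hat c_i,W]+\nu_i$ has norm at most $C(\tau^2+II'+\beta)$ in $L^1(Q)$.
Finally, we replace the vector fields and brackets by those of $G_\infty$ and
$H_\infty$, and $\hat c_i$ by $MX_i$. This changes the coefficients by
$O(\Lambda/r)$. After an integration by parts we get, for
$\zeta\in C_c^\infty(Q)$,
\begin{equation}\label{weak}
\Big|\int(D_iW+\nu_i)\,\zeta\Big|
\le C\|\zeta\|_{C^1}\big(\beta+I(I'+\Lambda/r)\big).
\end{equation}
Here we used $\tau^2\le CII'+2\beta$.

The function $\varphi^\flat=\varphi-2^q\varphi\circ\delta_2$ is supported in
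the cube $Q$ and has vanishing moments of degree less than $N$. It can
therefore be written as $\sum_{|\alpha|=N}\partial^\alpha\varphi_\alpha$ with
$\varphi_\alpha\in C_c^\infty(Q)$. By Lemma~\ref{finite},
$\partial^\alpha u=P_\alpha(DW+\nu)$. So \eqref{weak} gives
\[
|S_rw(x)-S_{r/2}w(x)|=r^j\Big|\int u\,\varphi^\flat\Big|
\le Cr^j\big(\beta+I(I'+\Lambda/r)\big).
\]
Since $r^jI\le C\|w-b\|$ and $I'\le Cr^{1-j}\|\nabla w\|$, this is the
assertion.
\end{proof}

\subsection{Rates of convergence}

In this subsection we bound the error $v=p-M_0\pi$ in the ergodic theorem. Only
the case $j=1$ of \eqref{rank} is needed. We measure $v$ in three ways:
\begin{gather*}
\omega(x,r)=\inf_b\sup_{B(x,r)}|v-b|,\qquad
m(x,r)=\inf_b\av_{B(x,r)}|v-b|,\\
E(x,r)=\inf_{\ell}\sup_{B(x,r)}|v-\ell|,
\end{gather*}
where $b$ runs over constants and $\ell$ over affine functions. All three are
at most $Cr$.

\begin{lem}\label{step}
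There is $C$ such that, for all small enough $\theta,\kappa,\eta>0$, there is
$r_0$ for which the following hold whenever $x\in G$ and $r\ge r_0$.
\begin{enumerate}
\item[(i)] If $\omega(x,r)\le\eta r$, then
\[
E(x,\theta r)\le\big(C\theta^2+C_\kappa\sqrt\eta\,\big)E(x,r)
+C\sup_{y\in B(x,r)}E(y,\kappa r)+r_0 .
\]
\item[(ii)] In all cases,
\[
m(x,\theta r)\le\Big(C\theta+C_\theta\log(1/\kappa)
\sqrt{\omega(x,r)/r}\,\Big)m(x,r)+C\kappa r .
\]
\end{enumerate}
Of the three parameters, $C_\kappa$ depends only on $\kappa$ and $C_\theta$
only on $\theta$.
\end{lem}

\begin{proof}
Take $p'$ and $v'$ as in Lemma~\ref{flat} and \eqref{energy}, with $\eps$ to be
chosen. We mark the three quantities for $v'$ with primes. They differ from
those for $v$ by at most $\sup|v'-v|$. The map $\psi'=\psi\exp(p'-p)$ satisfies
$A_{\psi'}X_i=X_ip'+e_i$, with $e_i\in\h^2$ bounded by some
$\Lambda=\Lambda(\eps)\ge1$.

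Let $\ell$ be affine, with slope in $\mathcal U-M_0$. We apply
Proposition~\ref{lin} to $\psi'$ with $j=1$ and $w=v'-\ell$, taking for $b$ the
mean of $w$. Since $\|w-b\|\le\min(\|w\|,Ct)$ on a ball of radius $Kt$, we get,
for $t\ge\Lambda$,
\begin{equation}\label{dyad}
|S_tv'(y)-S_{t/2}v'(y)|\le C\Lambda+
C\big(\av_{B(y,Kt)}|\nabla w|^2\big)^{1/2}
\big(\av_{B(y,Kt)}|w|^2\big)^{1/2}.
\end{equation}
The constant $C$ does not depend on $\eps$.

Put $r_1=r/(4K)$ and $r_2=2^{-i}r_1$, where $i$ is the least integer with
$2^{-i}\le\kappa$. On $B(x,r/4)$ we write
\begin{equation}\label{split}
v'=S_{r_1}v'+(S_{r_2}v'-S_{r_1}v')+(v'-S_{r_2}v').
\end{equation}
For large $r$, the middle term is a sum of $i$ differences to which
\eqref{dyad} applies. The balls which occur lie in $B(x,r/2)$.

(i) Take $\eps=\eta$ and let $\ell$ realize $E'(x,r)$. For large $r$ we have
$\omega'(x,r)\le2\eta r$. The slope of $\ell$ is then at most $C\eta$, so
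$\ell$ is admissible. By \eqref{energy},
$\av_{B(x,r/2)}|\nabla w|^2\le C\eta$. Hence the middle term of \eqref{split}
is at most $C_\kappa(\Lambda+\sqrt\eta\,E'(x,r))$. The last term is at most
$CE'(y,\kappa r)$ at the point $y$, since $S_{r_2}$ fixes affine functions. By
\eqref{S2} applied to $w$, the first term is within $C\theta^2E'(x,r)$ of an
affine function on $B(x,\theta r)$. Removing the primes adds a constant, which
we include in $r_0$.

(ii) Let $\ell$ be a constant which realizes $m'=m'(x,r)$, and put
$\omega'=\omega'(x,r)$. On $B(x,r)$ we have $|w|\le3\omega'$, so the average of
$|w|^2$ is at most $3\omega'm'$. We average \eqref{dyad} over $y\in B(x,r/4)$
and use the Cauchy--Schwarz inequality, Fubini's theorem and \eqref{energy}.
The result is at most
\[
C\Lambda+C\big((\eps+m'/r)\,\omega'm'\big)^{1/2}
\le C\Lambda+Cr\sqrt\eps+Cm'\sqrt{\omega'/r}.
\]
The average of the middle term of \eqref{split} over $B(x,\theta r)$ is at most
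$C_\theta\log(1/\kappa)$ times this. The last term is at most $C\kappa r$. By
\eqref{S1}, the first term is within $C\theta m'$ of a constant on
$B(x,\theta r)$. Choose $\eps$ so small that the term containing $\sqrt\eps$
contributes at most $\kappa r$. The term containing $\Lambda$ and the removal
of the primes contribute $O(\sqrt r)$, which is at most $\kappa r$ for
large~$r$.
\end{proof}

\begin{lem}\label{schauder}
For each $\sigma\in(0,1/2]$ there are $\eta_\sigma,r_\sigma,C_\sigma>0$ with
the following property. Let $r_\sigma\le t_*\le R$, and suppose that
$\omega(y,r)\le\eta_\sigma r$ for all $y\in B(x,R)$ and $r\ge t_*$. Then
\[
\omega(x,t)\le C_\sigma\Big(t_*^{1-\sigma}t^\sigma
+\frac tR\,\omega(x,R)\Big)\qquad\text{for }t_*\le t\le R .
\]
\end{lem}

\begin{proof}
We will choose $\kappa\le\theta$ and $\eta=\eta_\sigma$ in Lemma~\ref{step},
and then let $r_\sigma$ be the corresponding $r_0$. Put $d_y=R-d(x,y)$ and
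\[
\Psi(y,t)=(t/d_y)^{3/2}E(x,R)+t_*^{1-\sigma}t^\sigma,\qquad
\Theta=\sup_{0<t\le d_y}\frac{E(y,t)}{\Psi(y,t)} ,
\]
where the supremum is over both $y$ and $t$. It is finite because
$E(y,t)\le Ct$. The ratio is at most $C$ if $t\le t_*$, and at most
$(2/\theta)^{3/2}$ if $t\ge\theta d_y/2$.

In the remaining case put $r=t/\theta\le d_y/2$. Then
$\Psi(y,r)\le\theta^{-3/2}\Psi(y,t)$ and $r_\sigma\le\Psi(y,t)$. For
$z\in B(y,r)$ we have $d_z\ge d_y/2$, so
$\Psi(z,\kappa r)\le3(\kappa/\theta)^\sigma\Psi(y,t)$. Lemma~\ref{step}(i)
gives
\[
\frac{E(y,t)}{\Psi(y,t)}\le\Big(C\theta^{1/2}
+C(\kappa/\theta)^\sigma+C_\kappa\theta^{-3/2}\sqrt\eta\,\Big)\Theta+1 .
\]
Choose $\theta$, then $\kappa$, then $\eta$, so that the bracket is at most
$1/2$. It follows that $\Theta\le C_\sigma$.

Let $\ell_t$ realize $E(x,t)$. If $t\le t'\le2t$, the slopes of $\ell_t$ and
$\ell_{t'}$ differ by at most $CE(x,t')/t$. The slope of $\ell_R$ is at most
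$C\omega(x,R)/R$. Summing over dyadic scales, we find that the slope of
$\ell_t$ is at most $C_\sigma\big((t_*/t)^{1-\sigma}+\omega(x,R)/R\big)$.
Together with the bound on $E(x,t)$, this proves the lemma.
\end{proof}

The hypothesis of Lemma~\ref{schauder} concerns all balls, while the ergodic
theorem allows sparse exceptional balls at every scale. We now use
Lemma~\ref{step}(ii) to exclude them.

\begin{thm}[Rate of convergence]\label{rate}
For every $\sigma>0$ there is $C$ such that $\omega(x,t)\le Ct^\sigma$ for all
$x\in G$ and $t\ge1$.
\end{thm}

\begin{proof}
Let $\eta=\eta_{1/2}$, and call $(y,t)$ \emph{bad} if $\omega(y,t)>\eta t$.
Suppose that there are bad pairs with arbitrarily large $t$. Since
$\sup_{B_r}|v|=o(r)$, the numbers
\[
\varrho_T=\sup\{t/d(e,y):(y,t)\text{ is bad and }t\ge T\}
\]
are positive and tend to zero as $T\to\infty$. Choose a bad pair $(y_T,t_T)$
with $t_T\ge T$ and $t_T/R_T\ge\varrho_T/2$, where $R_T=d(e,y_T)$. If $(y,t)$
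is bad, $t\ge T$ and $y\in B(y_T,R_T)$, then $t\le2\varrho_TR_T\le4t_T$. So
Lemma~\ref{schauder} applies at $y_T$ with $t_*=5t_T$ and $R=R_T$. As
$R_T/t_T\to\infty$ and $\omega(y_T,R_T)=o(R_T)$, we obtain
\begin{equation}\label{root}
\limsup_{T\to\infty}\frac{\omega(y_T,\lambda t_T)}{t_T}\le C\sqrt\lambda
\qquad\forall\lambda\ge5 .
\end{equation}

Put $\bar m(\lambda)=\limsup_{T\to\infty}m(y_T,\lambda t_T)/t_T$. For large
$\lambda$, apply Lemma~\ref{step}(ii) with $r=\lambda t_T$ and
$\kappa=\lambda^{-q-2}$, and let $T\to\infty$. By \eqref{root},
\[
\bar m(\theta\lambda)\le
\big(C\theta+C_\theta\lambda^{-1/4}\log\lambda\big)\bar m(\lambda)
+C\lambda^{-q-1}.
\]
If $\theta$ is fixed and small, the bracket is at most $\theta^{3/4}$ for all
large $\lambda$. Iteration gives
\[
\bar m(\lambda)\le\theta^{3i/4}\,\bar m(\theta^{-i}\lambda)+C\lambda^{-q-1}
\qquad\forall i\ge1 .
\]
The first term tends to zero as $i\to\infty$, by \eqref{root}. Comparing
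volumes, we get $\bar m(2)\le C\lambda^q\bar m(\lambda)\le C/\lambda$, and so
$\bar m(2)=0$.

On the other hand, $(y_T,t_T)$ is bad and $v$ is Lipschitz. So for every
constant $b$, the inequality $|v-b|\ge\eta t_T/2$ holds on a ball of radius
$ct_T$ inside $B(y_T,2t_T)$, where $c>0$ is fixed. Hence $\bar m(2)>0$, a
contradiction.

Thus there are no bad pairs with large $t$. Lemma~\ref{schauder}, with
$R\to\infty$, now gives $\omega(x,t)\le C\sqrt t$ for all $x$ and all $t\ge1$.
The hypothesis of that lemma then holds for every $\sigma\le1/2$ and a suitable
$t_*$. A second application, again with $R\to\infty$, finishes the proof.
\end{proof}

If the original map is a quasi-isometry, so is $\psi$. Theorem~\ref{main2} is
therefore the case of the lower central series, with $\ell=M_0\pi$.

\subsection{Lifting of homomorphisms}\label{lift}

We now straighten $\psi$ on large balls, one layer at a time. Each step may
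increase the Lipschitz constant by a subpolynomial factor.

\begin{defn}[Tame family]
A family of smooth maps $\phi_R\colon B_R\to H$, defined for all large $R$, is
\emph{tame} if $\phi_R(e)=e$ and
\[
\sup_{B_R}\big(|A_{\phi_R}|+|a_{\phi_R}-a_\psi|\big)\le R^{o(1)} .
\]
It has \emph{depth} $j$ if each $A_{\phi_R}$ is constant modulo $\h^j$.
\end{defn}

By \eqref{MC}, depth $j$ means that $\phi_R$ modulo $H^j$ is the restriction of
a homomorphism. Tameness is preserved if $\phi_R$ is replaced by the
restriction of $\phi_{R^\nu}$ to $B_R$, for a fixed $\nu\ge1$. By
\eqref{gauge}, it is also preserved if $\phi_R$ is replaced by
$\phi_R\exp u_R$, where $u_R(e)=0$ and $|u_R|+|du_R|\le R^{o(1)}$.

We will use H\"ormander's inequality \cite{Ho}. If a real polynomial $P$ has a
nonempty real zero set $\mathcal Z$, there are $C,c>0$ such that
\begin{equation}\label{hor}
\operatorname{dist}(T,\mathcal Z)\le C(1+|T|)^C|P(T)|^c\qquad\text{for all }T.
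\end{equation}

\begin{lem}\label{average}
Let $(\phi_R)$ be a tame family of depth $j$, and let $\n$ be an ideal with
$[\h^j,\h^j]\subset\n\subset\h^j$. Put
$\bar A_R=\int A_{\phi_R}(\delta_Ry)\chi(y)\,dy$. There is $c>0$ such that, for
large $R$, the map $\bar A_R$ modulo $\n$ is within $R^{-c}$ of a Lie algebra
homomorphism $\g\to\h/\n$.
\end{lem}

\begin{proof}
Average \eqref{MC} with the same weight. After an integration by parts, the
right side is at most $R^{-1+o(1)}$. The function $A_{\phi_R}-\bar A_R$ has
mean zero and takes values in $\h^j$. So the average of the left side is
$\bar A_R[X,Y]-[\bar A_RX,\bar A_RY]$ modulo $\n$. Now apply \eqref{hor} on
$\operatorname{Hom}(\g,\h/\n)$ to $P(T)=\sum|T[X,Y]-[TX,TY]|^2$, where the sum
is over pairs of basis vectors. Its zero set contains $0$, and
$|\bar A_R|\le R^{o(1)}$.
\end{proof}

\begin{pro}\label{depth}
There is a tame family of depth $k+1$.
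\end{pro}

\begin{proof}
By Theorem~\ref{rate}, the restrictions of $\psi\exp(-v)$ form a tame family of
depth $2$. Suppose that $(\phi_R)$ has depth $j$, where $2\le j\le k$.

We first arrange that the homomorphism $\phi_R\bmod H^j$ lifts to $H/H^{j+1}$.
Apply Lemma~\ref{average} to $\phi_{R^\nu}$ with $\n=\h^{j+1}$. This gives a
homomorphism $\rho_R\colon G\to H/H^{j+1}$, whose derivative has norm at most
$R^{o(1)}$. Modulo $\h^j$, this derivative is within $R^{-c\nu}$ of the
derivative of $\rho'_R=\phi_{R^\nu}\bmod H^j$. Define $u_R$, with values in
$V_1\oplus\dots\oplus V_{j-1}$, by
\[
\rho'_R\exp u_R=\rho_R\quad\text{modulo }H^j .
\]
Then $u_R(g)$ is a polynomial in $g$ and the two derivatives, and it vanishes
when they agree. So $|u_R|+|du_R|\le R^{C-c\nu}$ on $B_R$ for large $R$, with
$C$ independent of $\nu$. Fix $\nu>C/c$ and replace $\phi_R$ by
$\phi_{R^\nu}\exp u_R$.

We now have $\phi_R=\rho_R\exp w$ modulo $H^{j+1}$, for a function
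$w\colon B_R\to V_j$ with $w(e)=0$. Since $V_j$ is central in $\h/\h^{j+1}$,
\[
A_{\phi_R}=A_{\rho_R}+dw\quad\text{modulo }\h^{j+1}.
\]
Modulo $H^2$, the homomorphism $\rho_R$ has the form $M\pi$, and $M\to M_0$
because $a_{\phi_R}=L\pi+o(R)$ on $B_R$. So Proposition~\ref{lin} applies, with
$C_0=1$ and some $\Lambda\le R^{o(1)}$ which also bounds $|dw|$. It gives
\[
|S_rw-S_{r/2}w|\le C\Lambda^2\quad\text{on }B_{R/2},\qquad
\Lambda\le r\le r_1=R/(2K).
\]
We also have $|w-S_rw|\le C\Lambda r$ for such $r$. Summing over dyadic scales,
we get $|w-S_{r_1}w|\le C\Lambda^2\log R$ on $B_{R/2}$.

Since $|w|\le\Lambda R$, the estimate \eqref{S2} shows that $S_{r_1}w$ is
within $C\Lambda$ of an affine function on $B_{\sqrt R}$. Thus there is a
homomorphism $\ell\colon G\to V_j$ with $|w-\ell|\le R^{o(1)}$ on
$B_{\sqrt R}$, and its slope is at most $R^{o(1)}$. Modulo $H^{j+1}$, the map
$\phi_R\exp(\ell-w)$ is the homomorphism $\rho_R\exp\ell$. The restrictions of
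these maps to $B_{\sqrt R}$, indexed by $\sqrt R$, form a tame family of depth
$j+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quot}]
Take a tame family of depth $k+1$. Since $\h^{k+1}$ is abelian,
Lemma~\ref{average} applies with $\n=0$. It gives homomorphisms
$\rho_R\colon\g\to\h$ with $\rho_R-\bar A_R\to0$. As $a_{\phi_R}=L\pi+o(R)$ on
$B_R$, an integration by parts shows that $\bar A_RX_i\to LX_i$ modulo
$[\h,\h]$. The map $L$ is onto. So for large $R$ the image of $\rho_R$ is a
subalgebra which projects onto $\h/[\h,\h]$. Since $\h$ is nilpotent, this
subalgebra is $\h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The lower central series shows that $H$ is stiff. If $G$ is quasi-isometric to
$H$, Theorem~\ref{quot} gives a surjective homomorphism $\g\to\h$, which maps
each $\gamma_i\g$ onto $\gamma_i\h$. The two groups have the same degree of
growth, so $\sum_i\dim\gamma_i\g=\sum_i\dim\gamma_i\h$. Hence
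$\dim\g=\dim\h$, and the homomorphism is an isomorphism.
\end{proof}

\section{Applications}\label{appl}

\subsection{Unitriangular groups}

Let $\mathrm{UT}_n(\R)$ be the group of upper triangular matrices with ones on
the diagonal. It has class $n-1$.

\begin{thm}
Let $n\ge4$. Theorem~\ref{main1} applies to $\mathrm{UT}_n(\R)$ and to every
group with the same graded Lie algebra.
\end{thm}

\begin{proof}
The layer $V_j$ is spanned by the elementary matrices $E_{i,i+j}$. The lines of
rank at most one form a closed subvariety of the projective space of
$V_j\otimes\C$, which is invariant under the diagonal torus. If it is nonempty,
it contains a fixed point, that is, some $E_{i,i+j}$. But $E_{i,i+j}$ has rank
$(i-1)+(n-i-j)=n-1-j$. This is at least two when
$j\le\lfloor(n-1)/2\rfloor$.
\end{proof}

\subsection{Groups with deep relations}

The next result places no restriction on the number or the form of the
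relations.

\begin{thm}
Let $\mathfrak f$ be the free Lie algebra on $n\ge2$ generators, and let
$\h=\mathfrak f/\mathfrak r$ be nilpotent of class $s\ge2$. Suppose that
$\mathfrak r\subset\gamma_{\lfloor s/2\rfloor+2}\,\mathfrak f$ and, if $n=2$,
that $\mathfrak r\subset\gamma_4\mathfrak f$. Then Theorem~\ref{main1} applies
to $H$.
\end{thm}

\begin{proof}
The layers of degree at most $\lfloor s/2\rfloor+1$ are those of
$\mathfrak f$, and commuting elements of a free Lie algebra are proportional.
So for a nonzero $v\in V_j\otimes\C$, the map $\ad v$ has rank $n$ on
$V_1\otimes\C$ if $2\le j\le\lfloor s/2\rfloor$, and rank $n-1$ if $j=1$. If
$n=2$ and $j=1$, complete $v$ to a basis $v,v'$. Then $[v,v']$ and $[v,[v,v']]$
are independent.
\end{proof}

\subsection{Groups with a common cone}

The graded Lie algebra is far from determining the groups to which
Theorem~\ref{main1} applies.

\begin{thm}
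There are uncountably many pairwise non-quasi-isometric groups of class three
with the same graded Lie algebra and the same Betti numbers.
\end{thm}

\begin{proof}
Let $F=F_1\oplus F_2\oplus F_3$ be the free nilpotent Lie algebra of class
three on eight generators. Its layers have dimensions $8$, $28$ and $168$. Fix
a plane $P\subset F_2$ and a complement $F_3'$ of $[F_1,P]$ in $F_3$. For
$T\in\operatorname{Hom}(P,F_3')$, the space
\[
\mathfrak r_T=\{x+Tx:x\in P\}+[F_1,P]
\]
is an ideal. The graded Lie algebra of $F/\mathfrak r_T$ does not depend on
$T$, and the nonzero elements of its first layer have rank at least $7-2=5$. By
Theorem~\ref{main1}, two of these groups are quasi-isometric only if they are
isomorphic.

An isomorphism lifts to an automorphism of $F$ which carries one ideal to the
other. The action of an automorphism on $F_2\oplus F_3$ depends only on its
component $F_1\to F_1\oplus F_2$. So each isomorphism class is a semialgebraic
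set of parameters $T$ of dimension at most $8\cdot36=288$. The parameter space
has dimension at least $2(168-16)=304$. Hence there are uncountably many
classes, and the Betti numbers take only finitely many values.
\end{proof}

\subsection{Quotients and discrete groups}

Theorem~\ref{quot} also gives invariants of groups which are not stiff, and a
rigidity statement for finitely generated groups.

\begin{thm}
Quasi-isometric simply connected nilpotent Lie groups have the same stiff
quotients. A finitely generated group which is quasi-isometric to a stiff group
$H$ has a subgroup of finite index isomorphic to a lattice in $H$.
\end{thm}

\begin{proof}
For the first assertion, compose a quasi-isometry with a quotient map and apply
Theorem~\ref{quot}. For the second, the theorems of Gromov \cite{Gr} and Malcev
give a subgroup of finite index which is a lattice in a simply connected
nilpotent Lie group $G$. This group is quasi-isometric to $H$. The proof of
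Theorem~\ref{main1} uses only that $H$ is stiff, so $G$ is isomorphic to $H$.
\end{proof}

\begin{rema}
If $H$ is stiff, so is $H\times\R^d$, since $\R^d$ can be placed in a deep term
of the filtration. So some groups with nonrigid cones are covered as well.
Noncentral directions of rank one are a real obstacle to our method. In their
presence the linearized equation has infinitely many independent solutions, and
Lemma~\ref{finite} fails. A positive answer to the following question would
prove the full conjecture.
\end{rema}

\begin{qu}
Does Theorem~\ref{quot} hold for every simply connected nilpotent Lie
group~$H$?
\end{qu}

\begin{thebibliography}{99}

\bibitem{AY} G. Antonelli and R. Young, Ergodic maps and the cohomology of
nilpotent Lie groups, preprint (2024).

\bibitem{Au} T. Austin, Integrable measure equivalence for groups of polynomial
growth, \emph{Groups Geom. Dyn.} \textbf{10} (2016), 117--154.

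\bibitem{Bj} M. Bj\"orklund, The asymptotic shape theorem for generalized first
passage percolation, \emph{Ann. Probab.} \textbf{38} (2010), 632--660.

\bibitem{BD} D. Boivin and Y. Derriennic, The ergodic theorem for additive
cocycles of $\mathbb Z^d$ or $\R^d$, \emph{Ergodic Theory Dynam. Systems}
\textbf{11} (1991), 19--39.

\bibitem{BK} P. Buser and H. Karcher, \emph{Gromov's almost flat manifolds},
Ast\'erisque \textbf{81} (1981).

\bibitem{Ca} A. P. Calder\'on, A general ergodic theorem, \emph{Ann. of Math.}
\textbf{58} (1953), 182--191.

\bibitem{CF} M. Cantrell and A. Furman, Asymptotic shapes for ergodic families
of metrics on nilpotent groups, arXiv:1508.00244.

\bibitem{Co} Y. Cornulier, On the quasi-isometric classification of locally
compact groups, in \emph{New Direct} \emph{ions in Locally Compact Groups},
London Math. Soc. Lecture Note Ser. \textbf{447} (2018), 275--342.

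\bibitem{DR} B. Doubrov and O. Radko, Graded nilpotent Lie algebras of infinite
type, \emph{J. Lie Theory} \textbf{20} (2010), 525--541.

\bibitem{FM} B. Farb and L. Mosher, Problems on the geometry of finitely
generated solvable groups, \emph{Contemp. Math.} \textbf{262} (2000), 121--134.

\bibitem{GK} T. Gotfredsen and D. Kyed, Cohomological induction and uniform
measure equivalence, \emph{Fund. Math.} (2021).

\bibitem{Gr} M. Gromov, Groups of polynomial growth and expanding maps,
\emph{Publ. Math. IH\'ES} \textbf{53} (1981), 53--78.

\bibitem{Gu} Y. Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions
harmoniques, \emph{Bull. Soc. Math. France} \textbf{101} (1973), 333--379.

\bibitem{Ho} L. H\"ormander, On the division of distributions by polynomials,
\emph{Ark. Mat.} \textbf{3} (1958), 555--568.

\bibitem{KMX} B. Kleiner, S. M\"uller and X. Xie, Pansu pullback and rigidity
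of mappings between Carnot groups, preprint (2020).

\bibitem{LPT} C. Llosa Isenrich, G. Pallier and R. Tessera, Cone-equivalent
nilpotent groups with different Dehn functions, \emph{Proc. London Math. Soc.}
\textbf{126} (2023), 704--789.

\bibitem{OW} A. Ottazzi and B. Warhurst, Contact and 1-quasiconformal maps on
Carnot groups, \emph{J. Lie Theory} \textbf{21} (2011), 787--811.

\bibitem{Pa1} P. Pansu, Croissance des boules et des g\'eod\'esiques ferm\'ees
dans les nilvari\'et\'es, \emph{Ergodic Theory Dynam. Systems} \textbf{3}
(1983), 415--445.

\bibitem{Pa2} P. Pansu, M\'etriques de Carnot--Carath\'eodory et
quasiisom\'etries des espaces sym\'etriques de rang un, \emph{Ann. of Math.}
\textbf{129} (1989), 1--60.

\bibitem{Pr} D. Preiss, Differentiability of Lipschitz functions on Banach
spaces, \emph{J. Funct. Anal.} \textbf{91} (1990), 312--345.

\bibitem{Sa} R. Sauer, Homological invariants and quasi-isometry, \emph{Geom.
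Funct. Anal.} \textbf{16} (2006), 476--515.

\bibitem{Sh} Y. Shalom, Harmonic analysis, cohomology, and the large-scale
geometry of amenable groups, \emph{Acta Math.} \textbf{192} (2004), 119--185.

\bibitem{Si} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial
Differential Equations} \textbf{5} (1997), 391--407.

\end{thebibliography}

\end{document}
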